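\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newfont{\wncyr}{wncyr10 at 12pt}
\newcommand{\Sha}{\mbox{\wncyr Sh}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\oh}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fC}{{\mathfrak C}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bff}{{\mathbf f}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
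\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\op}{{\operatorname{op}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tensor}{\otimes}
\newcommand{\mult}{\times}
\newcommand{\ra}{\longrightarrow}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}

\begin{document}

\title[Explicit descent and the rank in subexponential time]%
{Explicit descent and the rank of an elliptic curve in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

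\begin{abstract}
Assuming the generalised Riemann hypothesis and the conjecture of Birch and
Swinnerton-Dyer, we show that the rank of any elliptic curve over~$\Q$ of
height~$H$ can be computed in expected time $O_\eps(H^\eps)$, for every
$\eps>0$. This follows from an algorithm for $p^k$-descent whose running time
is polynomial in~$p^k$, with an exponent that does not depend on~$p$. The main
tool is a recursive method for trivialising central simple algebras over the
division fields of the curve. It relies on the Merkurjev-Suslin theorem, and
needs class groups only for number fields of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be the elliptic curve $y^2=x^3+a_4x+a_6$ with $a_4,a_6\in\Z$, and let
$H=\max(4|a_4|^3,27a_6^2)$ be its height. This paper is about the cost of
finding the rank of~$E(\Q)$.

There are two classical approaches. The first, which goes back to
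Manin~\cite{Manin}, assumes the conjecture of Birch and Swinnerton-Dyer and
evaluates derivatives of $L(E,s)$ at $s=1$. The number of terms required is
about the square root of the conductor, and so is exponential in the length
of the input. The second is descent. For fixed~$n$ the $n$-Selmer group can be
found from class groups and units (see \cite{SS}, \cite{paperIII}
and~\cite{Etienne}), and this takes subexponential time. However it gives
only an upper bound for the rank, since the Tate-Shafarevich group
$\Sha(\Q,E)$ also contributes. To remove that contribution one must let $n$
grow with~$H$, and the class groups involved are then out of reach. As far as
we know, no subexponential algorithm for the rank has been published, under
any standard conjectures.

We show that descent does lead to such an algorithm. By GRH we mean the
Riemann hypothesis for all Hecke $L$-functions. We say that $E$
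\emph{satisfies BSD} if its rank and analytic rank agree, $\Sha(\Q,E)$ is
finite, and the leading term of $L(E,s)$ at $s=1$ is as conjectured.

\begin{Theorem}\label{main}
Assume GRH. There is a randomised algorithm that, given any elliptic curve
$E/\Q$, returns an upper bound for $\rank E(\Q)$ in expected time
$O_\eps(H^\eps)$ for every $\eps>0$. If $E$ satisfies BSD, then this upper
bound is equal to the rank.
\end{Theorem}

A recent preprint \cite[Theorem~1.1]{OAI} proves that $E$ satisfies BSD
whenever its $p^\infty$-Selmer group has corank at most~$1$ for some
prime~$p$. We use this only for the following corollary.

\begin{Corollary}\label{cor}
Assume GRH. In expected time $O_\eps(H^\eps)$ one can decide whether the
analytic rank of $E$ is $0$, is $1$, or is at least~$2$. In particular one can
decide whether $L(E,1)=0$.
\end{Corollary}

Both statements are deduced from a result on higher descents. We put
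$\LL=\exp(\sqrt{\log H\log\log H})$.

\begin{Theorem}\label{selmer}
Assume GRH. There is an absolute constant~$c$ with the following property.
For each prime $p>163$ there is a constant $C=C(p)$ such that, for all $E/\Q$
and all $n=p^k$, the group $\Sel^{(n)}(\Q,E)$ can be computed in expected
time at most $C\,n^c\LL^C$.
\end{Theorem}

It is essential that $c$ does not depend on~$p$. In brief, BSD bounds
$\#\Sha(\Q,E)$ by a fixed power $H^{c_1}$. Among any $t$ primes there is
therefore one for which the $p$-primary part has order at most $H^{c_1/t}$,
and a descent of about that level finds the rank. The cost is roughly
$H^{cc_1/t}$, and $t$ is ours to choose.

The explicit $n$-descent of Cremona, Fisher, O'Neil, Simon and Stoll
\cite{paperI}, \cite{paperII}, \cite{paperIII} depends on a `Black Box' that
identifies a split central simple algebra with a matrix algebra. The known
general algorithms for this (see \cite{paperIII} and~\cite{IRS}) are efficient
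when the base field is fixed. Most of our work goes into building a Black Box
for algebras of degree~$p$ over subfields of $\Q(E[p^k])$, where both the
degree and the discriminant are large.

Several of the ideas we use have antecedents. Climbing a tower of
$p$-extensions by solving norm equations is the method of Gauss for the
$2$-part of a quadratic class group; see~\cite{BS}. Kutas~\cite{Kutas}
trivialises quaternion algebras over a quadratic field by descending them
to~$\Q$. Castel~\cite{Castel} uses auxiliary primes to avoid factoring. Other
sources are named where they are used.

We make no claim that the algorithm is practical. The constant $C(p)$ is
computable, but we know no explicit bound for it. The algorithm does not find
generators for~$E(\Q)$, nor the order of $\Sha(\Q,E)$.

\section{Background and overview}\label{bckgd}

Until Section~\ref{rank} we assume GRH, and fix an odd prime $p$ and a power
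$n=p^k$. We let $F=\Q(E[n])$, and let $S$ be the set consisting of $p$ and the
primes dividing the discriminant of the given equation for~$E$. We also write
$S$ for the set of primes above these in any number field. Thus $F/\Q$ has
degree at most~$n^4$, and is unramified outside~$S$.

The word \emph{bounded} will mean bounded in terms of $p$ alone. Constants
implied by $\ll$ and $O(\ )$ may depend on~$p$, with one exception: an
exponent written as $O(1)$, or implicit in the word `polynomial', is always
absolute.

We write $\Delta_K$ for the absolute value of the discriminant of a number
field~$K$. If $K\subset F$ has degree~$m$, then
$\log\Delta_K\ll m\log(2m)\log H$ by \cite[Section~1]{Serre}. We put
\[ X=(n\log H)^{c_0}, \]
where $c_0$ is a sufficiently large absolute constant. The set $S$ can be
found in expected time $\LL^{O(1)}$ by~\cite{LP}. The field~$F$, its Galois
group, and the ring of integers of any subfield can then be found in time
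$\ll X^{O(1)}$, since the ramified primes are known; see \cite{BL}
and~\cite{Lenstra}.

Let $K$ be a field containing a primitive $p$th root of unity~$\zeta$. The
\emph{symbol} $(a,b)$ is the $K$-algebra generated by $x$ and $y$, subject to
$x^p=a$, $y^p=b$ and $yx=\zeta xy$. We call $a$ its \emph{slot}. We write
$(a,b)_q$ for the analogous algebra of degree~$q$, and use additive notation
in $\Br(K)$. We need the following results.

\begin{enumerate}\addtolength{\itemsep}{1mm}
\item[(MS)] Every element of $\Br(K)[p]$ is a sum of symbols
(Merkurjev and Suslin~\cite{MS}).
\item[(RT)] If $L/K$ has degree $q$, then the corestriction of a symbol
over~$L$ is a sum of at most $q$ symbols over~$K$ (Rosset and Tate~\cite{RT}).
\item[(B)] Under GRH, the class group of a number field $K$ is generated by the
primes of norm at most $12\log^2\Delta_K$ (Bach~\cite{Bach1}).
\item[(U)] Under GRH, for $K$ a number field of bounded degree and $\Sigma$ a
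finite set of primes, generators for the $\Sigma$-units can be computed, as
power products, in expected time polynomial in the length of the input and in
$\exp(\sqrt{\log\Delta_K\log\log\Delta_K})$ (de~Boer, Pellet-Mary and
Wesolowski \cite[Part~2]{BPW}).
\end{enumerate}

\noindent
We also use the fact that an algebra over a totally complex number field that
splits at all primes, with at most one exception, is split. We refer to this
as \emph{reciprocity}.

\begin{Definition}
Algebras are central simple, of bounded degree, and given by structure
constants. A \emph{trivialisation} of $A$ is an isomorphism
$A\to\Mat_d(K)$. An \emph{equivalence} between $A$ and $B$ is a trivialisation
of $A\tensor B^\op$. An \emph{instance} over a number field $K$ is an algebra
$A$ that is known to be split, together with a maximal order
$\Lambda\subset A$. To \emph{solve} the instance is to find a trivialisation.
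\end{Definition}

The numbers we meet are far too large to factor. The maximal order takes the
place of a factorisation.

\medskip

The algorithm has five parts. The first, in Section~\ref{small}, is a
collection of operations that increase heights by at most a constant factor,
and of reductions that bring heights back down.

The second, in Section~\ref{cyclic}, replaces an instance over~$K$ by a few
instances over a subfield~$K'$, when $K/K'$ is cyclic. By (MS) each new algebra
is a sum of symbols. If $[K:K']=p$ then the number of symbols is bounded, but
we have no control over the bound. A recursion based on this step alone would
give Theorem~\ref{selmer} with an exponent depending on~$p$. There is however
a class of symbols, which we call radical, for which the number is polynomial
in $[K:K']$.

The third part, in Section~\ref{short}, shortens any sum of symbols to length
$[K:K']+1$, at the price of solving some radical instances.

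The fourth, in Section~\ref{box}, combines these in the division fields
of~$E$, which have cyclic subextensions of large degree. A very long sum is
shortened using a subfield very far down the tower, where instances are
correspondingly easier. In this way the unknown bound from (MS) ends up in
$C(p)$ and not in~$c$.

The fifth, in Section~\ref{sel}, uses the resulting Black Box to solve norm
equations, and so computes the Selmer group. The application to ranks is in
Section~\ref{rank}.

\section{Keeping the Heights Small}\label{small}

In this section $K$ is a subfield of $F$ that contains~$\zeta$, and
$m=[K:\Q]$. The \emph{height} of a tuple $(x_1,\ldots,x_r)$ over~$K$ is the
absolute logarithmic Weil height of $(1:x_1:\ldots:x_r)$. The height of a
subspace of $K^r$ is that of its Pl\"ucker point. The height of a full
$\oh_K$-lattice $M\subset K^r$, for example a fractional ideal, is
$\frac1m\log N\fd$, where $\fd$ is the largest integral ideal with
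$\fd\oh_K^r\subset M\subset\fd^{-1}\oh_K^r$. Here $r$ is always bounded. With
respect to a reduced basis of~$\oh_K$, an object of height $h$ takes
$\ll(h+X)^{O(1)}$ bits to write down.

\begin{Definition}
A procedure is \emph{cheap} if, on input of height at most~$h$, it runs in
expected time $\ll(h+X)^{O(1)}$ and its output has height $\ll h+X$.
\end{Definition}

Since the bound on the height is linear in~$h$, a composite of boundedly many
cheap procedures is cheap. We use the following standard algorithms without
further comment (see \cite{Cohen} and~\cite{Lenstra}). None of them factors
an integer.

\begin{enumerate}\addtolength{\itemsep}{1mm}
\item[(a)] Sums, products, intersections, inverses and multiplier rings of
lattices are cheap. So is the Chinese remainder theorem, followed by LLL
reduction of the solution. In particular we can cheaply find an element
of a fractional ideal $\fa$ that generates $\fa$ at all primes dividing a
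given ideal.
\item[(b)] An order can cheaply be made maximal at a given list of prime
ideals~\cite{IR}. The bound on the height holds since the new order lies in
the trace dual of the old one. The discriminant then tells us whether the
algebra splits at these primes.
\item[(c)] Given some ideals, we can find in polynomial time pairwise coprime
integral ideals, of which the given ones are power products~\cite{Ge}.
\item[(d)] For a given prime $v$ and $g\mid n$, we can compute in
$K_v^\mult/K_v^{\mult g}$ in time polynomial in $g$ and the length of the
input.
\item[(e)] If $(y)=\fa\fb^g$ with $\fa$ of height~$h$, then LLL reduction of
$\fb^{-1}$, with weights $|y|_v^{1/g}$ at the infinite places, gives an element
of $yK^{\mult g}$ of height $\ll h+gX$. Likewise every ideal can be multiplied
by a known element so as to have height $\ll X$.
\end{enumerate}

The next lemma is the usual argument by generic points. It turns theorems that
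hold over all fields into algorithms.

\begin{Lemma}\label{universal}
Let $k_0$ be a number field, and let $Y_1,Y_2,\ldots\to Z$ be morphisms of
affine $k_0$-schemes of finite type. Suppose that for every field
$L\supset k_0$, every point of $Z(L)$ lifts to some $Y_i(L)$. Then $Z$ is a
finite disjoint union of reduced locally closed subschemes, over each of which
one of the $Y_i$ has a section. In particular, if these data depend only
on~$p$ and $k_0\subset K$, then lifting a point of $Z(K)$ is cheap.
\end{Lemma}

\begin{proof}
The generic point of an irreducible component of $Z$ lifts to some~$Y_i$, and
the lift extends to a dense open subset of that component. We remove this
subset and conclude by Noetherian induction. A point is then lifted by
evaluating a fixed list of rational functions.
\end{proof}

The sections can be found by an exhaustive search that depends only on~$p$. We
always take $k_0$ to be a cyclotomic field. For example, the lemma shows that
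equivalences can cheaply be composed, tensored and used to transport
trivialisations; that an equivalence between algebras of the same degree gives
an isomorphism; and that every identity between symbols gives an equivalence.
It also applies to statements about a Kummer extension
$L[\theta]/(\theta^q-t)$, with $q$ a bounded power of~$p$. Here we take $t$ as
a coordinate on~$Z$, and include among the $Y_i$ the scheme of $p$th roots
of~$t$. This disposes of the points where the extension is not a field.

Maximal orders can be transported as well. An equivalence between $A$ and $B$
makes some $K^r$ into an $(A,B)$-bimodule. If $\Lambda\subset A$ is a maximal
order and $M=\Lambda\oh_K^r$, then $\{b\in B:Mb\subset M\}$ is a maximal order
in~$B$ by \cite[Section~21]{Reiner}. It is cheap to compute.

\begin{Lemma}\label{redtriv}
Let $A$ have height at most $h$. Given any trivialisation of $A$, we can find
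in polynomial time another of height $\ll h+X$.
\end{Lemma}

\begin{proof}
Let $d$ be the degree of $A$. The trivialisation gives a minimal left ideal
$I\subset A=K^{d^2}$. By \cite{Schmidt} the lattice $I\cap\oh_K^{d^2}$, of rank
$md$ over~$\Z$, has covolume at most $\Delta_K^{d/2}e^{mh(I)+O(m)}$. So LLL
finds a non-zero $x\in I$ with $h(x)\le h(I)/d+O(X)$.

Left multiplication by $x$ has rank~$d$. Its image is $xA$, and its kernel is
the orthogonal complement of $Ax=I$ for the trace form, and so has height
$h(I)+O(h+1)$. The $d\times d$ minors of a matrix of rank~$d$ are the products
of the Pl\"ucker coordinates of its image and of its kernel, up to signs and a
common factor. Therefore
\[ h(xA)+h(I)\le d\,h(x)+O(h+1). \]
Hence the minimal right ideal $xA$ has height $\ll h+X$. The action of $A$ on
it gives the trivialisation required.
\end{proof}

From now on every solution of an instance is reduced in this way. The next
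lemma uses the lattice considered in \cite{paperIII} and~\cite{IRS}.

\begin{Lemma}\label{redalg}
Given an instance $(A,\Lambda)$ over~$K$, we can cheaply find an instance
$(A',\Lambda')$ of height $\ll m^2+\log\Delta_K$, with $\deg A'\le\deg A$, and
an equivalence between $A$ and~$A'$.
\end{Lemma}

\begin{proof}
Let $A$ have degree $d$, and let $h$ be the height of the input. Among the
combinations of the basis with bounded integer coefficients there is an
element with separable reduced characteristic polynomial. Adjoining a root
gives a trivialisation of height $\ll h+1$ over an extension of degree at
most~$d$. Extending each infinite place, we obtain an isomorphism
\[ A\tensor_\Q\R\cong\Mat_d(\C)^{m/2} \]
and hence a Euclidean norm. The trace form on $\Lambda$ is unimodular, so
$\Lambda$ has covolume at most $\Delta_K^{d^2/2}$. Applying LLL, with
polynomially many bits of precision, we find a $\Z$-basis $(x_i)$ of~$\Lambda$
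with $\sum_i\log\|x_i\|\ll m^2+\log\Delta_K$.

Suppose that $\|x_i\|\ge1/2$ for all $i$. Then
$\log\|x_i\|\ll m^2+\log\Delta_K$ for each~$i$. We choose a $K$-basis from
among the~$x_i$. Its structure constants are found by Cramer's rule from the
algebraic integers $\Trd(x_ix_j)$ and $\Trd(x_ix_jx_l)$, and $\Lambda$ lies
between its span and the trace dual of its span. So in this basis
$(A,\Lambda)$ has the height required.

Otherwise some $x=x_i$ has $\|x\|<1$, and so has height $\ll h+1$. Its reduced
norm is an algebraic integer with all conjugates less than~$1$ in absolute
value, and is therefore zero. We write $Ax=Ae$ with $e$ idempotent, replace $A$
by the equivalent algebra $eAe$, transport the order, and start again. The
degree has dropped, so this happens fewer than $d$ times.
\end{proof}

Finally we need to find prime elements. The following lemma is a variant of
the sampling theorem in \cite[Part~1]{BPW}.

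\begin{Lemma}\label{prime}
Let $\fa$ be a fractional ideal and $\fm$ an integral ideal of~$K$. Let
$x_0\in\fa$ generate $\fa$ at all primes dividing~$\fm$. Then we can cheaply
find $x\in x_0+\fa\fm$ such that $x\fa^{-1}$ is a prime ideal.
\end{Lemma}

\begin{proof}
By the Chinese remainder theorem we may assume that $\fm$ is divisible by all
primes of norm less than $(m+\log\Delta_K)^3$. This adds $O(X)$ to its height.
Let $\rho$ be the residue at $s=1$ of $\zeta_K(s)$ with the Euler factors
at~$\fm$ removed. Then $\rho\ll1$ by~\cite{Bach2}.

We fix a smooth probability density on the annulus $1\le|z|\le2$, and let $f$
be the product of copies of it on $K\tensor\R=\C^{m/2}$. Let
$B=\exp(C_1(h+X))$, with $C_1$ a large constant, and let $Y=B^m/N\fa$. The
algorithm samples $z$ with density~$f$, rounds $Bz$ to a point $x$ of
$x_0+\fa\fm$ using a reduced basis, and repeats until $x\fa^{-1}$ is prime.
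The basis vectors have length at most $B^{1/2}$. So up to an error
$B^{-1/3}$ in total variation, each $x$ is drawn with probability
$f(x/B)\covol(\fa\fm)/B^m$. It suffices to show that a trial succeeds with
probability $\gg1/\log Y$.

For an ideal $\fb$ let $w(\fb)$ be the sum of $f(x/B)$ over those
$x\in x_0+\fa\fm$ with $x\fa^{-1}=\fb$. This is the value at $\fb$ of a smooth
function on the id\`ele class group modulo~$\fm$, obtained by summing $f$ over
the units that are $1$ modulo~$\fm$. That group is the product of $\R$ and a
compact group, of volume $V$ say. Fourier inversion gives
\begin{equation}\label{fourier}
 w(\fb)=\frac1V\sum_\chi\frac1{2\pi i}\int_{\operatorname{Re}s=2}
   \hat f(\chi,s)\,Y^s\,\chi(\fb)N\fb^{-s}\,ds .
\end{equation}
Here $\chi$ runs over the Hecke characters modulo $\fm$ up to norm twist, and
$|\hat f(\chi,s)|$ is a product of $m/2$ fixed rapidly decreasing functions of
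the archimedean parameters of~$(\chi,s)$. A packing argument shows that $K$ has
$e^{O(m)}$ integers with all conjugates $O(1)$. Poisson summation over the
units therefore shows that at most $Ve^{O(m)}$ characters have their
archimedean parameters in any given unit box.

Let $\psi$ be the von Mangoldt function of~$K$. We sum \eqref{fourier} against
$\psi(\fb)$ and move the contour to $\operatorname{Re}s=3/4$. By GRH, $L'/L$ is
bounded there by a constant times the logarithm of the analytic conductor
\cite[Chapter~5]{IK}. Hence
\[ \sum_\fb\psi(\fb)w(\fb)=\frac{B^m}{\rho\,\covol(\fa\fm)}
     +O\bigl(Y^{3/4}e^{O(m)}\log(\Delta_KN\fm)\bigr). \]
The main term is the residue from the trivial character. To evaluate it we
note that replacing $\psi$ by~$1$ multiplies this residue by~$\rho$, and gives
a weighted count of lattice points. Proper prime powers contribute less than
the error term. Since $\covol(\fa\fm)\le\Delta_K^{1/2}N\fa N\fm$, the main term
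dominates when $C_1$ is large. As $\rho\ll1$, and $\psi\ll\log Y$ on the
support of~$w$, the lemma follows.
\end{proof}

\section{Descending an Algebra through a Cyclic Extension}\label{cyclic}

In this section and the next, $K/K'$ is a cyclic extension of subfields
of~$F$, of bounded degree $q=p^j$, and $K'$ contains the $pq$th roots of unity.
We let $\sigma$ generate the Galois group. A Lagrange resolvent gives
$K=K'(\theta)$ with $\theta^q\in K'$ and $h(\theta)\ll X$. If $q=1$ we take
$\theta=1$. Since $K/K'$ is unramified outside~$S$, a $\sigma$-invariant ideal
of $K$ comes from $K'$, away from~$S$.

\begin{Definition}
An element $\alpha\in K^\mult$ is \emph{radical} if
$\alpha\in K'^\mult\theta^i$ for some $i$ prime to~$p$. A \emph{radical
instance} is an instance whose algebra is given as a symbol with radical slot.
\end{Definition}

If $\alpha$ is radical, then $\sigma(\alpha)/\alpha$ is a primitive $q$th root
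of unity. In particular it is a $p$th power in~$K'$.

\begin{Proposition}\label{descend}
Let $q>1$. Suppose we are given an instance $(A,\Lambda)$ over~$K$ and a
trivialisation of $A^{\tensor p}$.
\begin{enumerate}\addtolength{\itemsep}{1mm}
\item We can solve $(A,\Lambda)$ by a bounded number of cheap steps, and by
solving at most $q(j+1)$ instances over~$K'$. Each of the algebras $D$ in
these instances comes with a trivialisation of $D^{\tensor p}$, and has degree
bounded in terms of $q$ and $\deg A$.
\item If $(A,\Lambda)$ is radical, then we can cheaply find an equivalence
between each $D$ and a sum of $q$ symbols over~$K'$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) We put $A_0=A$ and $A_{i+1}={}^\sigma\!A_i\tensor A_i^\op$. These algebras
are split, and the corresponding tensor products of conjugates of $\Lambda$
are maximal orders. Since $(\sigma-1)^q\in p\Z[\sigma]$, the trivialisation
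of $A^{\tensor p}$ gives one of~$A_q$ by Lemma~\ref{universal}. So it is enough
to pass from a trivialisation of $A_{i+1}$ to one of~$A_i$ by solving $j+1$
instances over~$K'$. Let $\Lambda_i$ be the maximal order in~$A_i$.

The trivialisation of $A_{i+1}$ gives a $\sigma$-semilinear automorphism
$\phi$ of~$A_i$. By the Skolem-Noether theorem, $\phi^q$ is conjugation by some
$a\in A_i^\mult$. Then $\phi(a)a^{-1}$ lies in $K^\mult$ and has norm~$1$. By
Hilbert's Theorem~90 we may scale $a$ so that $\phi(a)=a$. For
$\kappa\in K'^\mult$ we form the generalised cyclic algebra
(see~\cite[Chapter~XI]{Albert})
\[ B_\kappa=\bigoplus_{l=0}^{q-1}A_iu^l,\qquad
   uxu^{-1}=\phi(x),\qquad u^q=\kappa a . \]
This is central simple over $K'$, and $B_\kappa\tensor K$ is equivalent
to~$A_i$. Its class is that of $B_1$ plus that of the cyclic algebra
$(K/K',\sigma,\kappa)$. We choose $\kappa$ so that $B_\kappa$ is split, and so
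that we know a maximal order.

The lattice $P=\Lambda_iu\Lambda_i=\Lambda_i\phi(\Lambda_i)u$ is an invertible
$\Lambda_i$-bimodule. So $P^q$ is a two-sided fractional ideal
of~$\Lambda_i$, and $P^q=\kappa\fc\Lambda_i$ for a fractional ideal $\fc$
of~$K$ that does not depend on~$\kappa$. Since $P$ commutes with $P^q$, the
ideal $\fc$ is $\sigma$-invariant. Let $w\notin S$ be a prime of $K'$ at which
$\kappa\fc$ is trivial. Localising at~$w$ we have $P=\Lambda_iu'$, where $u'$
normalises $\Lambda_i$ and $u'^q\in\Lambda_i^\mult$. As $w$ is unramified
in~$K$, it follows that
\[ M=\Lambda_i\oplus P\oplus\cdots\oplus P^{q-1} \]
is an Azumaya order at~$w$. In particular $B_\kappa$ splits at~$w$.

Now let $w\in S$. Since $B_1$ is split by~$K$, there is a class $\kappa_w$ in
$K'^\mult_w$ modulo $q$th powers for which $B_{\kappa_w}$ splits at~$w$. A
random class has this property with probability at least $1/q$, so we find one
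by trial, using~(b). By Lemma~\ref{prime} we find $\kappa$ lying in all these
classes, such that $\kappa\fc$ is equal, away from~$S$, to a prime $\fq$
of~$K'$. Then $B=B_\kappa$ is split by reciprocity. We obtain a maximal order
by taking the left order of~$M$ and making it maximal at $S$ and~$\fq$.

We have $q[B]=\Cor[A_i]$, and $A_i^{\tensor p}$ is a product of conjugates of
$A^{\tensor p}$ and its opposite. So Lemma~\ref{universal} trivialises
$B^{\tensor pq}$. We now solve in turn the instances
\[ D=B^{\tensor q},\ B^{\tensor q/p},\ \ldots,\ B^{\tensor p},\ B . \]
At each stage $D^{\tensor p}$ has already been trivialised. The trivialisation
of $B$ gives one of~$A_i$.

(ii) The argument is that of Tignol~\cite{Tignol}. Let $\alpha$ be the slot
of~$A$. Since $\sigma(\alpha)/\alpha$ is a $p$th power, each $A_i$ is
equivalent to a symbol with slot~$\alpha$. So we have an explicit
trivialisation of $D$ over $K(\alpha^{1/p})=K'(t^{1/pq})$, where
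$t=\alpha^q\in K'$. This extension of $K'$ is cyclic of degree~$pq$.

Over any field containing the $pq$th roots of unity, these data force $D$ to
be a sum of $q$ symbols. Indeed $[D]=(t,x)_{pq}$ for some $x\in K'^\mult$.
Since $(t,x)_q=p[D]=0$, we have $x=N_{K/K'}(y)$ for some~$y$. Hence
\[ [D]=\Cor_{K/K'}(\alpha^q,y)_{pq}=\Cor_{K/K'}(\alpha,y), \]
and (RT) applies. By Lemma~\ref{universal} the symbols and the equivalence
are cheap to find.
\end{proof}

\section{Shortening a Sum of Symbols}\label{short}

We keep the notation of the last section, and allow $q=1$. The first lemma
adapts Matzri's method~\cite{Matzri} for bounding symbol length over $C_m$
fields. In place of a zero of a form of degree~$p$ it uses a linear relation
over~$K'$.

\begin{Lemma}\label{eliminate}
Given $q+1$ symbols over $K$, we can cheaply find an equivalence between their
sum and the sum of $q$ symbols and of at most $q+1$ further symbols whose slots
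lie in~$K'$.
\end{Lemma}

\begin{proof}
Let the symbols be $(a_i,b_i)$. The $q+1$ elements $a_ib_1\cdots b_{i-1}$
satisfy a non-trivial linear relation with coefficients $\kappa_i\in K'$. For
each $i$ with $\kappa_i\ne0$ we write
$(a_i,b_i)=(\kappa_ia_i,b_i)+(\kappa_i,b_i^{-1})$ and set the second term
aside. We may therefore assume that each $\kappa_i$ is $0$ or~$1$. It remains
to remove one symbol.

Let $r$ be the last index with $\kappa_r=1$. Put $s_r=a_r$, and
$s_i=\kappa_ia_i+b_is_{i+1}$ for $i<r$. The relation says that $s_1=0$. We work
downwards from $i=r-1$. Suppose that $s_{i+1}\ne0$, and that the symbols with
indices $i+1,\ldots,r$ have been rewritten, without changing their number, so
that one of them is $(s_{i+1},e)$. We have
\[ (a_i,b_i)+(s_{i+1},e)=(a_i,b_is_{i+1})+(s_{i+1},a_ie). \]
If $s_i=0$, then the first symbol on the right is $(a_i,-a_i)=0$ and we are
done. Otherwise we rewrite it with slot~$s_i$, using $(a,b)=(a+b,-b/a)$ if
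$\kappa_i=1$ and $(a,b)=(b,a^{-1})$ if $\kappa_i=0$, and continue.
\end{proof}

The symbols set aside will be combined by giving them a common slot, as
in~\cite{Tate}. We do not know at which primes they ramify, so we need a
maximal order that is given by a formula.

\begin{Lemma}\label{order}
Let $v\nmid p$ be a prime of $K$. Suppose that $w$ is a unit at~$v$, and that
$a$ and $(w-1)/a$ are integral at~$v$. Let $x,y$ be the generators of the symbol
$(a,w)$. Then $x$, $y$ and $z=x^{-1}(y-1)$ generate an $\oh_v$-order isomorphic
to $\Mat_p(\oh_v)$.
\end{Lemma}

\begin{proof}
If $a$ is a unit, this is the usual Azumaya order generated by $x$ and~$y$.
Otherwise $w=\omega^p$ with $\omega\equiv1\pmod a$ in~$\oh_v$. The algebra then
acts on a basis $e_0,\ldots,e_{p-1}$ by $ye_i=\zeta^i\omega e_i$,
$xe_i=e_{i+1}$ for $i<p-1$, and $xe_{p-1}=ae_0$. We find that
\[ ze_0=\frac{\omega-1}{a}\,e_{p-1},\qquad
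   ze_i=(\zeta^i\omega-1)e_{i-1}\quad(i>0). \]
All three matrices are integral. Polynomials in $y$ give the diagonal matrix
units, and then $x$ and $z$ give those next to the diagonal.
\end{proof}

By Nakayama's lemma the order is spanned by the words of length at most $p^2$
in $x$, $y$ and~$z$.

\begin{Proposition}\label{merge}
Suppose we are given a bounded number $N$ of symbols over~$K$ with slots
in~$K'$. We can find an equivalence between their sum and a single symbol by a
bounded number of cheap steps, and by solving $2pN$ radical instances over~$K$.
\end{Proposition}

\begin{proof}
We apply (c) to the entries of the symbols and their conjugates, away
from~$S$. This gives a $\sigma$-stable set of pairwise coprime ideals, which we
call \emph{blocks}. Away from $S$ each entry is a power product of blocks, so
it has an \emph{exponent} at each block. Blocks need not be prime or
squarefree.

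For each prime $w\in S$ of $K'$ we choose $c_w\in K'^\mult_w$ that is not a
$p$th power in $K_v$, where $v\mid w$. This is possible since
$K'^\mult_w/K'^{\mult p}_w$ has order at least~$p^2$, and $K_v/K'_w$ is cyclic.

\medskip
\emph{Step 1: simplifying the slots.}
Let $(\kappa,b)$ be one of the symbols. For $1\le i\le p-1$ let $\fa_i$ be the
product of those blocks at which the exponent of~$\kappa$, reduced modulo~$p$,
is at least~$i$. This ideal is $\sigma$-invariant, and so is~$(\theta)$. We can
therefore choose $\alpha_i\in K'^\mult\theta$ with $(\alpha_i)=\fa_i\fr_i$ away
from~$S$, where $\fr_i$ is an integral ideal of $K'$ prime to all blocks. We
add each $\fr_i$ to the set of blocks as soon as it is chosen. We put
$\alpha_0=\alpha_1\cdots\alpha_{p-1}/\kappa$. Then
\[ (\kappa,b)=(\alpha_0,b^{-1})+(\alpha_1,b)+\cdots+(\alpha_{p-1},b). \]
Each $\alpha_i$ is radical, and its exponent at each block is either $1$ or a
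multiple of~$p$.

We can also arrange that
\begin{equation}\label{indep}
 \alpha_i\notin\langle c_w\rangle K_v^{\mult p}
 \qquad\text{for $0\le i\le p-1$ and all $v\mid w\in S$.}
\end{equation}
If $K_v=K'_w$, we prescribe the local classes of
$\alpha_1,\ldots,\alpha_{p-1}$ suitably. There is room for this because the
subgroup to be avoided has index at least~$3$. The choice of $v$ above $w$ is
immaterial, as $\sigma(\alpha_i)/\alpha_i$ is a $p$th power. If instead
$\Gal(K_v/K'_w)=\langle\tau\rangle$ has order $q_v>1$, then \eqref{indep} is
automatic. Indeed, if $\alpha_i\in K'^\mult_wy^p$, then $\tau(y)/y$ is a root of
unity of order $pq_v$. It lies in~$K'_w$, and so cannot have norm~$1$.

Doing this for each symbol, we are left with $pN$ symbols $(\alpha,b)$.

\medskip
\emph{Step 2: the common slot.}
We choose $c\in K'^\mult$ that agrees with $c_w$ modulo $p$th powers for each
$w\in S$, and whose ideal away from~$S$ is the product of all the blocks and an
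integral ideal prime to them. We make this last ideal a block too. So $c$ has
exponent $1$ at every block.

For each of our symbols $(\alpha,b)$ we will find $d\in K^\mult$ such that
\begin{equation}\label{two}
 (\alpha,b/d)\qquad\text{and}\qquad(\alpha/c,d)
\end{equation}
are split, together with maximal orders. These are radical instances. Solving
them gives equivalences $(\alpha,b)\sim(\alpha,d)\sim(c,d)$. Symbols with the
same slot add up to a single symbol, so this will complete the proof.

Let $v\in S$. By \eqref{indep}, $\alpha$ and $c$ are independent in
$K_v^\mult/K_v^{\mult p}$. The Hilbert symbol is non-degenerate, so a random
class $d_v$ makes both algebras \eqref{two} split at $v$ with
probability~$p^{-2}$. We find such a class by trial.

Let $\fB$ be a block, at which $\alpha$ and $b$ have exponents $e$ and~$f$. We
put
\[ d_\fB=\begin{cases} b\alpha^{-f}&\text{if $e=1$,}\\
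   a^f,\ \text{ where } a=c^{1+e}/\alpha,&\text{if $p\mid e$.}\end{cases} \]
By Lemma~\ref{prime} we find $d$ that lies in the class $d_v$ for each
$v\in S$, satisfies $d/d_\fB\equiv1\pmod\fB$ for each block~$\fB$, and is a
unit at all other primes except for a single known prime~$\fq$.

\medskip
\emph{Step 3: the maximal orders.}
Replacing the generators by monomials gives isomorphisms
$(a,b)\cong(au^p,b)\cong(a,a^fb)\cong(a^{-1},b^{-1})$. So at a block $\fB$ the
algebras \eqref{two} may be presented as
\begin{align*}
 &(\alpha,\ d_\fB/d)&&\text{and}&&(\alpha/c,\ d)&&\text{if $e=1$,}\\
 &(\alpha c^{-e},\ b/d)&&\text{and}&&(a,\ d_\fB/d)&&\text{if $p\mid e$.}
\end{align*}
In two of these four symbols both entries are units at~$\fB$. In the other two
the slot generates $\fB$ locally, and the second entry is $1$ modulo~$\fB$. So
in each case Lemma~\ref{order} gives a single lattice that is an Azumaya order
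at every prime $v\mid\fB$. At the primes outside $S$, $\fq$ and the blocks, all
entries of \eqref{two} are units, and the standard lattice is an Azumaya order.
Both algebras are therefore split, by reciprocity.

We glue these lattices by the Chinese remainder theorem, take the left order,
and make it maximal at $S$ and~$\fq$. The coefficients of the monomials used at
$v\mid\fB$ have valuation $O(|v(\alpha)|+|v(b)|+|v(c)|)$. Hence the resulting
order has height $\ll h+X$.
\end{proof}

When $q=1$ every symbol has its slot in $K'$, and every element is radical.
Since maximal orders can be transported, we obtain the following.

\begin{Corollary}\label{sum}
An instance, given with an equivalence to a sum of $N$ symbols, can be solved
by cheap steps and by solving $2pN+1$ instances over the same field, each of
which is a single symbol.
\end{Corollary}

\section{A Black Box for the Division Fields}\label{box}

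By (MS) and Lemma~\ref{universal}, an algebra $D$ of bounded degree, given with
a trivialisation of $D^{\tensor p}$, can cheaply be made equivalent to a sum of
boundedly many symbols. We fix $s=s(p)\ge1$ such that $p^{s+1}$ symbols suffice
in degrees up to~$p$, and in all degrees that occur in
Proposition~\ref{descend}(i) when $q=p$ and $\deg A\le p$.

We choose a basis for $E[n]$, and view $\Gal(F/\Q)$ as a subgroup of
$\GL_2(\Z/n\Z)$. A $2\times2$ array of integers $\be=(e_{il})$ is
\emph{admissible} if
\[ s+1\le\min\be,\qquad\max\be\le k,\qquad\max\be-\min\be\le s . \]
We write $|\be|$ for the sum of its entries, and put
\[ U_\be=\{g\in\GL_2(\Z/n\Z):(g-1)_{il}\equiv0\bmod p^{e_{il}}
   \text{ for all }i,l\}. \]
Since $2\min\be>\min\be+s$, the map $g\mapsto g-1$ on $U_\be$ is additive
modulo $p^{\min\be+s}$. In particular $U_\be$ is a group. We let $K_\be$ be the
fixed field of $U_\be\cap\Gal(F/\Q)$. By the Weil pairing it contains the
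$p^{s+1}$th roots of unity.

Suppose that $\min\be\ge2s+1$ and $1\le j\le s$. Let $\be[j]$ be obtained from
$\be$ by subtracting $j$ from a largest entry. Then $\be[j]$ is admissible, and
the additivity just noted shows that $U_\be$ is normal in $U_{\be[j]}$ with
cyclic quotient of order~$p^j$. So $K_\be/K_{\be[j]}$ is cyclic of degree
dividing~$p^j$, and satisfies the hypotheses of Section~\ref{cyclic}. No
assumption on the image of Galois is needed.

\begin{Theorem}\label{blackbox}
Let $\be$ be admissible. An instance over $K_\be$ of height~$h$, whose algebra
is a symbol, can be solved in expected time $\ll(h+X)^{O(1)}\LL^C$, where $C$
depends only on~$p$.
\end{Theorem}

The proof is recursive. We start with the bottom of the tower, where we use
$S$-units as in~\cite{Fieker}.

\begin{Lemma}\label{base}
Theorem~\ref{blackbox} holds if $\min\be\le2s+1$.
\end{Lemma}

\begin{proof}
The field $K=K_\be$ has bounded degree, and $\log\Delta_K\ll\log H$. By
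Lemma~\ref{redalg} we may replace the instance by one of height $\ll\log H$.
The splitting field of a separable reduced characteristic polynomial is then a
Galois extension $M/K$ that splits the algebra, with $\log\Delta_M\ll\log H$.
Its group $G$ has bounded order~$g$. Linear algebra gives a $2$-cocycle
$\gamma:G\times G\to M^\mult$ of height $\ll\log H$, and turns any cochain
$f:G\to M^\mult$ with $\partial f=\gamma$ into a trivialisation.

We factor the values of $\gamma$ using~\cite{LP}. Let $\Sigma$ be the smallest
$G$-stable set of primes that contains their support and the generators
in~(B). The quotient of $M^\mult$ by the $\Sigma$-units is a permutation
module, and so has trivial~$H^1$. Therefore $f$ can be taken with values in the
$\Sigma$-units. We find it by (U) and linear algebra over~$\Z$.

The values of $f$ are power products, which may be too large to expand.
However, putting $u=\prod_\tau f(\tau)$, we have
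\[ f(\sigma)^g=\frac{u}{\sigma(u)}\prod_\tau\gamma(\sigma,\tau). \]
We reduce the exponents in $u$ modulo~$g$, expand, and apply~(e). This gives an
element $u_0=uw^g$ of height $\ll X$. The cochain
$f_0(\sigma)=f(\sigma)w/\sigma(w)$ has coboundary~$\gamma$, and satisfies the
displayed equation with $u_0$ in place of~$u$. So we recover a suitable cochain
by extracting $g$th roots and trying the boundedly many choices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{blackbox}]
By a \emph{call at $\be$} we mean the task of solving a symbol instance
over~$K_\be$. If $\min\be\le2s+1$ we use Lemma~\ref{base}. Otherwise we put
$\bff=\be[1]$ and proceed as follows.

\medskip
\emph{Step 1.} The $p$th tensor power of a symbol has a universal
trivialisation. So Lemmas \ref{redalg} and~\ref{redtriv} give an equivalent
instance $(A,\Lambda)$ with $\deg A\le p$, and a trivialisation of
$A^{\tensor p}$, all of height $\ll X$.

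\medskip
\emph{Step 2.} Proposition~\ref{descend}(i), applied to $K_\be/K_\bff$, asks us
to solve at most $2p$ instances $D$ over~$K_\bff$. (If $K_\be=K_\bff$ we take
$D=A$.) We treat each of them by Steps 3 and~4, having first written it as a
sum of at most $p^{s+1}$ symbols.

\medskip
\emph{Step 3.} For $j=s,s-1,\ldots,1$ in turn, we reduce the number of symbols
from at most $p^{j+1}+1$ to at most $p^j+1$. We use the extension
$K_\bff/K_{\bff[j]}$, of degree $q\le p^j$. Applying Lemma~\ref{eliminate} at
most $p^{j+1}$ times leaves at most $p^j$ symbols, together with at most
$2p^{2j+1}$ whose slots lie in $K_{\bff[j]}$. Proposition~\ref{merge} combines
the latter into one symbol, at the cost of at most $4p^{2j+2}$ radical
instances.

If $q=1$, each of these is a call at $\bff[j]$. If $q>1$, then
Proposition~\ref{descend} replaces each by at most $p^{2j}$ instances over
$K_{\bff[j]}$, and writes each of those as a sum of $q$ symbols. By
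Corollary~\ref{sum}, such an instance needs at most $3p^{j+1}$ calls. So this
stage makes at most $12p^{5j+3}$ calls at~$\bff[j]$.

\medskip
\emph{Step 4.} Now $D$ is a sum of at most $p+1$ symbols. By
Corollary~\ref{sum} we solve it with $2p(p+1)+1\le3p^2$ calls at~$\bff$.

\medskip
Let $R(\be)$ be the total number of calls that result from a call at~$\be$,
itself included. We claim that $R(\be)\le p^{7|\be|}$. Since
$|\bff|=|\be|-1$ and $|\bff[j]|=|\be|-1-j$, induction gives
\begin{align*}
 R(\be)&\le1+2p\cdot p^{7(|\be|-1)}
     \Bigl(3p^2+\sum_{j\ge1}12p^{5j+3}p^{-7j}\Bigr)\\
   &\le1+15p^{-4}p^{7|\be|}\le p^{7|\be|},
\end{align*}
as $p\ge3$. Notice that $s$ does not appear in this estimate. Since
$|\be|\le4k$, there are at most $n^{28}$ calls in all.

Apart from Lemma~\ref{base}, each call consists of a bounded number of cheap
steps and of further calls. After Step~1 all data have height $\ll X$, whatever
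the height of the input. The answer to each further call is reduced by
Lemma~\ref{redtriv}. So every call but the first has input of height $\ll X$,
with a constant that does not depend on the depth of the recursion. Each call
therefore spends expected time $\ll(h+X)^{O(1)}\LL^C$ outside the calls that it
makes, and the theorem follows.
\end{proof}

\section{Computing the Selmer Group}\label{sel}

Let $T$ consist of $S$ and all rational primes up to $12\log^2\Delta_F$. We
take $c_0$ large enough that $\sum_{\ell\in T}\log\ell\ll X$. In this section
ideals are ideals of the ring of $T$-integers. By (B) this ring is a principal
ideal domain, in every subfield $K$ of~$F$. So the group
\[ K(T,g)=\{x\in K^\mult/K^{\mult g}:
     (x)\text{ is the $g$th power of an ideal}\} \]
is the group of $T$-units modulo $g$th powers. If $g\mid n$ and $K$ contains the
$g$th roots of unity, then class field theory shows that $K(T,g)$ injects into
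$\prod_{v\in T}K_v^\mult/K_v^{\mult g}$. By (d) we can therefore do linear
algebra in $K(T,g)$, once we have generators.

\begin{Proposition}\label{units}
We can compute generators for $F(T,n)$ in expected time $\ll X^{O(1)}\LL^C$,
where $C$ depends only on~$p$.
\end{Proposition}

\begin{proof}
If $k\le2s+1$ this follows from (U). Otherwise we start from the array with all
entries $2s+1$, and raise the entries one at a time, in rotation. Omitting
repetitions we obtain a tower $K_0\subset K_1\subset\cdots\subset K_r=F$ of
fields~$K_\be$, with $r\le4k$, in which each step is cyclic of degree~$p$.

Let $L/K$ be one step, say $L=K(t^{1/p})$, with group generated by~$\sigma$ and
norm~$N$. We make two preliminary remarks. First, suppose that
$x\in K^\mult$ is a local norm at all primes in~$T$, and that we know an ideal
$\fA$ of $L$ with $(x)=N\fA$. Then the cyclic algebra $\bigoplus Lu^i$ with
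$u^p=x$ is a split symbol. The order $\bigoplus(\fA^{-1}u)^i$ is Azumaya away
from~$T$, and we make it maximal at~$T$. So Theorem~\ref{blackbox} and
Lemma~\ref{universal} find $y\in L$ with $Ny=x$. Secondly, if an ideal $\fC$
of~$L$ has trivial norm, then $\fC=\fD^{1-\sigma}$, where
\[ \fD=\sum_{i=0}^{p-1}\ \prod_{0\le l<i}\sigma^l(\fC). \]

To \emph{decompose} an ideal $\fA$ is to write it as $(y)\fB^p$. We show by
induction on~$i$ how to decompose ideals of $K_i$, and how to find a basis for
$K_i(T,p)$. We use (e) to reduce each ideal before decomposing it, and to
reduce each element we find, so that all heights are $\ll X$. For $i=0$ the
field has bounded degree. A reduced ideal then has norm at most $H^C$, so we
can factor it, and both tasks are done by~(U). Now let $L=K_i$ and $K=K_{i-1}$.

Given an ideal $\fA$ of $L$, we decompose $N\fA$, obtaining $x\in K^\mult$. Since
$\fA$ is principal, some element of $xK(T,p)$ is a norm. By linear algebra in
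the local groups we may therefore change $x$ so that it is a local norm at all
primes in~$T$. We have $(x)=N(\fA)\fb^p=N(\fA\fb)$ for a known ideal $\fb$
of~$K$. By the two remarks we find $y$ and $\fD$ with
\[ \fA\fb=(y)\fD^{1-\sigma}. \]
We decompose $\fb$ in~$K$, and repeat with $\fD$ in place of~$\fA$. Since
$(1-\sigma)^p\in p\Z[\sigma]$, after $p$ rounds we have decomposed~$\fA$. This
takes $p$ norm equations and $2p$ decompositions in~$K$. So a decomposition at
any level leads to $\ll(2p)^{4k}\le n^8$ norm equations and decompositions in
all.

Next we take a basis for the subgroup of $K(T,p)$ consisting of local norms at
the primes in~$T$. For each basis element~$x$, with $(x)=\fb^p$, we solve $Ny=x$
and write $(y)=\fb\fD^{1-\sigma}$. Decomposing $\fb$ and $\fD$ gives elements
$z\in K^\mult$ and $z'\in L^\mult$. Then $y/(zz'^{1-\sigma})$ lies in $L(T,p)$,
and its norm is $x$ modulo $p$th powers. Let $W$ be the $\F_p[\sigma]$-module
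generated by these elements and by $K(T,p)$.

We claim that $W=L(T,p)$. Let $\eta$ be a $T$-unit of~$L$. Multiplying by
$T$-units whose classes lie in~$W$, we may assume first that $N\eta$ is the
$p$th power of a $T$-unit of~$K$, and then that $N\eta=1$. So
$\eta=\eta_1^{1-\sigma}$. The ideal $(\eta_1)$ is invariant, hence is generated
by an element of~$K$, and so we may take $\eta_1$ to be a $T$-unit. Thus
$L(T,p)=W+(1-\sigma)L(T,p)$, and the claim follows from Nakayama's lemma. This
completes the induction.

Finally, let $x$ be a basis element of $F(T,p)$. If $(x)=\fA^{p^j}$, we
decompose $\fA=(y)\fB^p$ with $\fB$ reduced, and replace $x$ by $x/y^{p^j}$.
After $k-1$ such steps we have an element of $F(T,n)$, of height $\ll nX$, with
the same class modulo $p$th powers. These elements generate $F(T,n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{selmer}]
Since $p>163$, the Galois module $E[p]$ is irreducible by
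Mazur~\cite{Mazur}. We claim that the image of Galois in $\GL_2(\F_p)$ contains
a non-trivial scalar. If its order is divisible by~$p$, it contains
$\SL_2(\F_p)$. If not, and the claim fails, then it embeds in $\PGL_2(\F_p)$ and
has a cyclic quotient of order $p-1$. By the classification of subgroups it is
then cyclic of order $p-1$, and so reducible, a contradiction. Raising a lift
to a high power of~$p$, we see that $G=\Gal(F/\Q)$ contains a scalar
$g_0\not\equiv1\pmod p$.

It follows that $H^i(G,E[n])=0$ for all~$i$. Restriction to $F$ and the Weil
pairing therefore identify $H^1(\Q,E[n])$ with
$\Hom_G(E[n],F^\mult/F^{\mult n})$. The classes that satisfy the Selmer
conditions outside $T$ form the subgroup
\[ V=\Hom_G(E[n],F(T,n)), \]
which we compute by Proposition~\ref{units} and linear algebra.

It remains to impose the conditions at each $\ell\in T$. Let $\xi\in V$, and
let $T_1,T_2$ be our basis for~$E[n]$. The algebra
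$F[z_1,z_2]/(z_1^n-\xi(T_1),\,z_2^n-\xi(T_2))$ is graded by~$E[n]$. Its graded
semilinear automorphisms form an extension of $G$ by~$E[n]$, which we compute by
extracting $n$th roots in~$F$. The centraliser of a lift of $g_0$ maps
isomorphically to~$G$. Its fixed ring is the coordinate ring of the
$E[n]$-torsor $Y_\xi$ over $\Q$ with class~$\xi$. The condition at $\ell$ is that
$Y_\xi$ is isomorphic over $\Q_\ell$ to the torsor $[n]^{-1}(P)$, for some
$P\in E(\Q_\ell)/nE(\Q_\ell)$.

This last group has order at most~$n^3$. As usual (see~\cite{SS}),
representatives are found from the component group, the formal group and random
points on the reduction. We may take them to have rational $x$-coordinate. For
each representative, the scheme of isomorphisms between the two torsors is
\'etale of degree $n^2$ over $\Q(P)$, and we test in polynomial time whether it
has a $\Q_\ell$-point. By Tate local duality, the subgroup of $V$ that passes
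the test has index at most~$n^3$. So coset enumeration finds it with
polynomially many tests. The intersection of these subgroups is
$\Sel^{(n)}(\Q,E)$. The total expected time is $\ll X^{O(1)}\LL^C$, as
required.
\end{proof}

\section{Finding the Rank}\label{rank}

In this section implied constants are absolute. The following bound is well
known in substance, and is the only consequence of BSD that we use for
Theorem~\ref{main}.

\begin{Lemma}\label{shabound}
There is an absolute constant $c_1$ such that $\#\Sha(\Q,E)\le H^{c_1}$ whenever
$E$ satisfies BSD.
\end{Lemma}

\begin{proof}
Let $r$ be the rank and $\Omega$ the real period. The torsion subgroup has order
at most~$16$, so
\[ \#\Sha(\Q,E)\ll\frac{|L^{(r)}(E,1)|}{r!\,\Omega\,\Reg(E)} . \]
The conductor is $O(H)$, so the convexity bound and Cauchy's formula on
$|s-1|=1$ give $|L^{(r)}(E,1)|/r!\ll H$. The integral defining $\Omega$ gives
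$\Omega\gg H^{-1/12}$.

The canonical and naive logarithmic heights differ by $O(\log H)$. So $E(\Q)$
has at most $H^{O(1)}$ points of canonical height at most $\log H$. If $r>0$,
then van der Corput's form of Minkowski's theorem, applied to a cube of side
$2(\log H/r)^{1/2}$, shows that there are at least
$(\log H/r)^{r/2}\Reg(E)^{-1/2}$ such points. Since $r\ll\log H$ by
$2$-descent, we conclude that $\Reg(E)\ge H^{-O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t\ge1$. Let $p_1,\ldots,p_t$ be the first $t$ primes greater than~$163$, and
let $n_i$ be the least power of $p_i$ that exceeds $H^{c_1/t}$. Using
Theorem~\ref{selmer} we compute
\[ r_t=\min_{1\le i\le t}
   \left\lfloor\frac{\log\#\Sel^{(n_i)}(\Q,E)}{\log n_i}\right\rfloor . \]
For fixed $t$ this takes expected time $H^{cc_1/t+o(1)}$.

Let $r$ be the rank. Since $E(\Q)$ has no $p_i$-torsion, the exact sequence
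\[ 0\ra E(\Q)/n_iE(\Q)\ra\Sel^{(n_i)}(\Q,E)\ra\Sha(\Q,E)[n_i]\ra0 \]
shows that the Selmer group has order $n_i^r\cdot\#\Sha(\Q,E)[n_i]$. So
$r_t\ge r$. If $E$ satisfies BSD, then Lemma~\ref{shabound} gives
\[ \prod_{i=1}^t\#\Sha(\Q,E)[n_i]\le H^{c_1}<\prod_{i=1}^tn_i . \]
Hence $\#\Sha(\Q,E)[n_i]<n_i$ for some $i$, and $r_t=r$.

The formulae of Lemma~\ref{universal} are found by a terminating search, so the
procedure is uniform in~$t$. To obtain a single algorithm we run all these
procedures together, giving the $t$th a proportion $2^{-t}$ of the time, and
return the first answer to appear. The expected time is then $O_\eps(H^\eps)$
for every $\eps>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $r_t\le1$, then the $p_i^\infty$-Selmer group has corank at most $1$ for
some~$i$. If the analytic rank is at most~$1$, then the same is true by the
theorems of Gross-Zagier~\cite{GZ} and Kolyvagin~\cite{Kolyvagin}. In either
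case $E$ satisfies BSD by~\cite{OAI}, and so $r_t$ is equal to the analytic
rank. In the remaining case both numbers are at least~$2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Albert} A.A.~Albert, \emph{Structure of algebras}, AMS Colloquium
Publications 24, 1939.

\bibitem{Bach1} E.~Bach, Explicit bounds for primality testing and related
problems, \emph{Math. Comp.} 55 (1990), 355--380.

\bibitem{Bach2} E.~Bach, Improved approximations for Euler products, in
\emph{Number theory (Halifax, 1994)}, CMS Conf. Proc. 15, 1995, 13--28.

\bibitem{BPW} K.~de~Boer, A.~Pellet-Mary and B.~Wesolowski, Rigorous methods for
computational number theory, arXiv:2512.01588.

\bibitem{BS} W.~Bosma and P.~Stevenhagen, On the computation of quadratic
$2$-class groups, \emph{J. Th\'eor. Nombres Bordeaux} 8 (1996), 283--313.

\bibitem{BL} J.A.~Buchmann and H.W.~Lenstra, Jr., Approximating rings of
integers in number fields, \emph{J. Th\'eor. Nombres Bordeaux} 6 (1994),
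221--260.

\bibitem{Castel} P.~Castel, Solving quadratic equations in dimension 5 or more
without factoring, in \emph{ANTS X}, Open Book Series 1, 2013, 213--233.

\bibitem{Cohen} H.~Cohen, \emph{Advanced topics in computational number theory},
GTM 193, Springer, 2000.

\bibitem{paperI} J.E.~Cremona, T.A.~Fisher, C.~O'Neil, D.~Simon and M.~Stoll,
Explicit $n$-descent on elliptic curves, I. Algebra, \emph{J. reine angew.
Math.} 615 (2008), 121--155.

\bibitem{paperII} J.E.~Cremona, T.A.~Fisher, C.~O'Neil, D.~Simon and M.~Stoll,
Explicit $n$-descent on elliptic curves, II. Geometry, \emph{J. reine angew.
Math.} 632 (2009), 63--84.

\bibitem{paperIII} J.E.~Cremona, T.A.~Fisher, C.~O'Neil, D.~Simon and M.~Stoll,
Explicit $n$-descent on elliptic curves, III. Algorithms, \emph{Math. Comp.} 84
(2015), 895--922.

\bibitem{Etienne} F.~Etienne, An algorithm to compute Selmer groups via
resolutions by permutations modules, arXiv:2504.13506.

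\bibitem{Fieker} C.~Fieker, Minimizing representations over number fields II.
Computations in the Brauer group, \emph{J. Algebra} 322 (2009), 752--765.

\bibitem{Ge} G.~Ge, Recognizing units in number fields, \emph{Math. Comp.} 63
(1994), 377--387.

\bibitem{GZ} B.H.~Gross and D.B.~Zagier, Heegner points and derivatives of
$L$-series, \emph{Invent. Math.} 84 (1986), 225--320.

\bibitem{IR} G.~Ivanyos and L.~R\'onyai, Finding maximal orders in semisimple
algebras over~$\Q$, \emph{Comput. Complexity} 3 (1993), 245--261.

\bibitem{IRS} G.~Ivanyos, L.~R\'onyai and J.~Schicho, Splitting full matrix
algebras over algebraic number fields, \emph{J. Algebra} 354 (2012), 211--223.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, AMS
Colloquium Publications 53, 2004.

\bibitem{Kolyvagin} V.A.~Kolyvagin, Euler systems, in \emph{The Grothendieck
Festschrift II}, Progr. Math. 87, Birkh\"auser, 1990, 435--483.

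\bibitem{Kutas} P.~Kutas, Splitting quaternion algebras over quadratic number
fields, \emph{J. Symbolic Comput.} 94 (2019), 173--182.

\bibitem{Lenstra} H.W.~Lenstra, Jr., Algorithms in algebraic number theory,
\emph{Bull. Amer. Math. Soc.} 26 (1992), 211--244.

\bibitem{LP} H.W.~Lenstra, Jr. and C.~Pomerance, A rigorous time bound for
factoring integers, \emph{J. Amer. Math. Soc.} 5 (1992), 483--516.

\bibitem{Manin} Yu.I.~Manin, Cyclotomic fields and modular curves, \emph{Russian
Math. Surveys} 26 (1971), no.~6, 7--78.

\bibitem{Matzri} E.~Matzri, Symbol length in the Brauer group of a field,
\emph{Trans. Amer. Math. Soc.} 368 (2016), 413--427.

\bibitem{Mazur} B.~Mazur, Rational isogenies of prime degree, \emph{Invent.
Math.} 44 (1978), 129--162.

\bibitem{MS} A.S.~Merkurjev and A.A.~Suslin, $K$-cohomology of Severi-Brauer
varieties and the norm residue homomorphism, \emph{Izv. Akad. Nauk SSSR Ser.
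Mat.} 46 (1982), 1011--1046.

\bibitem{OAI} OpenAI, Exact Birch--Swinnerton-Dyer formula from low Selmer
corank, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{Reiner} I.~Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem{RT} S.~Rosset and J.~Tate, A reciprocity law for $K_2$-traces,
\emph{Comment. Math. Helv.} 58 (1983), 38--47.

\bibitem{SS} E.F.~Schaefer and M.~Stoll, How to do a $p$-descent on an elliptic
curve, \emph{Trans. Amer. Math. Soc.} 356 (2004), 1209--1231.

\bibitem{Schmidt} W.M.~Schmidt, On heights of algebraic subspaces and
diophantine approximations, \emph{Ann. of Math.} 85 (1967), 430--472.

\bibitem{Serre} J.-P.~Serre, Quelques applications du th\'eor\`eme de densit\'e
de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981), 123--201.

\bibitem{Tate} J.~Tate, Relations between $K_2$ and Galois cohomology,
\emph{Invent. Math.} 36 (1976), 257--274.

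\bibitem{Tignol} J.-P.~Tignol, Cyclic algebras of small exponent, \emph{Proc.
Amer. Math. Soc.} 89 (1983), 587--588.

\end{thebibliography}

\end{document}
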